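\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\comb}{comb}
\newcommand{\pST}{{\sc Steiner Tree}}
\newcommand{\pPST}{{\sc Planar Steiner Tree}}
\newcommand{\pTSP}{{\sc TSP}}
\newcommand{\pSTSP}{{\sc Subset TSP}}
\newcommand{\pSAT}{{\sc 3-SAT}}

\title{Nearly Tight Approximation Schemes for {\pPST} and {\pTSP}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
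\maketitle

\begin{abstract}
{\pST} and the traveling salesman problem ({\pTSP}) are the model problems for approximation schemes in weighted planar graphs. Klein [SIAM J.\ Comput., 2008] finds a $(1+\eps)$-approximate tour in time $2^{O(1/\eps^2)}n$. For {\pST}, the scheme of Borradaile, Klein and Mathieu [ACM Trans.\ Algorithms, 2009] has a much higher power of $1/\eps$ in the exponent. Known lower bounds only exclude exponents below $1/\eps$.

We close this gap up to lower-order factors in the exponent. We give deterministic approximation schemes with running time $2^{O((1/\eps)\log(1/\eps))}n^{O(1)}$ for {\pST}, {\pTSP} and {\pSTSP} in planar graphs with arbitrary nonnegative edge weights. We also show that an exponent of $(1/\eps)^{1-\delta}$ for {\pPST} would allow {\pSAT} instances with $M$ clauses to be solved in time $2^{O(M^{1-\delta/2})}$.
\end{abstract}

\section{Introduction}

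An instance of {\pST} is an undirected graph $G$ on $n$ vertices with nonnegative edge weights\footnote{Arithmetic operations on weights are counted as single steps.} $\omega$ and a set $T\subseteq V(G)$ of \emph{terminals}. The task is to find a lightest connected subgraph that contains $T$. In {\pSTSP} the input is the same, and the task is to find a lightest closed walk through $T$. The case $T=V(G)$ is {\pTSP}. All three problems remain NP-hard in planar graphs, and this paper is about how fast they can be approximated there.

\paragraph{Approximation Schemes in Planar Graphs}
Grigni et al.~\cite{GKP} gave an approximation scheme for {\pTSP} in unweighted planar graphs, and Arora et al.~\cite{AGKKW} handled weights in time $n^{O(1/\eps^2)}$. Klein~\cite{Klein08} improved the running times to $2^{O(1/\eps)}n$ without weights and $2^{O(1/\eps^2)}n$ with weights. His method has become the standard one. It first computes a \emph{spanner}, a subgraph of weight at most $L\cdot\opt$ that contains a near-optimal solution. It then contracts an $\eps/L$ fraction of the spanner to reach treewidth $O(L/\eps)$, and finishes with dynamic programming. For {\pSTSP}, Klein~\cite{Klein06} obtained $L=O(1/\eps^4)$. For {\pPST}, Borradaile et al.~\cite{BKK,BKM} reached the running time $O(2^{\poly(1/\eps)}n+n\log n)$, with a polynomial of rather large degree. The method continues to be extended, recently to geometric intersection graphs~\cite{KM}.

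\paragraph{The Dependence on $\eps$}
Marx~\cite{Marx07} gave evidence that planar problems such as {\pTSP} have no scheme with running time $2^{O((1/\eps)^{1-\delta})}n^{O(1)}$. In the Euclidean plane, Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW} achieved time $2^{O(1/\eps)}n\log n$ for both {\pTSP} and {\pST}. For weighted planar graphs we know of no published scheme, for any of our three problems, with an exponent below $1/\eps^2$. Better distance spanners cannot change this within Klein's method, since they may require $L=\Omega(1/\eps)$~\cite{ADDJS}.

\paragraph{Separators in the Solution}
Exact algorithms often use separators of the unknown solution in place of separators of the input. Kisfaludi-Bak, Nederlof and van Leeuwen~\cite{KNL} used this idea to solve {\pPST} with terminals on $k$ faces in time $2^{O(k)}n^{O(\sqrt k)}$, improving on Erickson et al.~\cite{EMV}. They separate the union of an optimal tree and a known subgraph that covers the terminals. Since the approximation schemes for {\pPST} rely on the one-face algorithm of~\cite{EMV}, they asked whether their approach could also lead to better approximation algorithms.

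\subsection{Our Results}

We show that separating such a union does lead to a better scheme, and in fact to a nearly optimal one.

\begin{theorem}\label{thm:main}
Given a planar $n$-vertex graph with nonnegative edge weights, a set of terminals and $\eps\in(0,\frac12]$, one can compute $(1+\eps)$-approximate solutions to {\pST} and to {\pSTSP} deterministically in time $2^{O((1/\eps)\log(1/\eps))}n^{O(1)}$.
\end{theorem}

The degree of the polynomial does not depend on $\eps$. The theorem is new already for {\pTSP}, where it lowers the exponent $1/\eps^2$ of~\cite{AGKKW,Klein08}. We have not optimized the dependence on $n$, and for fixed $\eps$ the earlier near-linear schemes remain faster.

The power of $1/\eps$ in Theorem~\ref{thm:main} is unlikely to be improved.

\begin{theorem}\label{thm:lower}
Let $0<\delta<1$. If {\pPST} has an approximation scheme with running time $2^{O((1/\eps)^{1-\delta})}n^{O(1)}$, even just for unit weights, then {\pSAT} instances with $M$ clauses can be solved in time $2^{O(M^{1-\delta/2})}$.
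\end{theorem}

Bounds of this kind are usually stated under the Exponential Time Hypothesis. Recent manuscripts announce that this hypothesis is false; see the account in~\cite{HM}. The savings reported there are polylogarithmic factors in the exponent, which is far from the conclusion of Theorem~\ref{thm:lower}.

\subsection{Our Techniques}\label{sec:techniques}

\paragraph{Our Algorithm}
Let $m\approx1/\eps$, and let $U$ be the union of an optimal solution and a known $2$-approximate Steiner tree $K$. Unlike a spanner, $U$ has weight $O(\opt)$. We decompose $U$ recursively along closed curves, and a dynamic program guesses the decomposition.

Suppose that the part of $U$ in the current region is covered by $m^2$ balls of radius $\rho$. Then a balanced curve passes through only $O(m)$ of their Voronoi cells, and it follows shortest paths inside them, as in the work of Marx and Pilipczuk~\cite{MP}. Patching the solution along these paths in the manner of Arora~\cite{Arora} costs $O(m\rho)$ and leaves $O(m)$ crossings. Unfortunately, a long path of $U$ needs balls at every scale, so each of the $\log n$ levels of the recursion may cost $\opt/m$. Losses of this type are the reason why guessing separators usually gives quasi-polynomial schemes (see e.g.~\cite{AW}).

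Our main idea is that balls lined up along a path do not need to be counted, because they hardly affect the treewidth. We show that at each scale $\rho$ all balls are lined up in this way except for a set $B_\rho$, where
\[
\textstyle\sum_\rho\rho\,|B_\rho|=O(\opt).
\]
This is a discrete relative of the estimates in the analyst's traveling salesman theorem~\cite{Jones,DS}, and we give a short direct proof. We split each region at the finest scale at which it contains at most $m^2$ exceptional balls. The patching then costs $O(\opt/m)$ over all levels together.

As in Marx et al.~\cite{MPP}, the set of terminals enclosed by a curve can be read off from its crossings with a known tree. Our curves cross $K$ only along $O(m)$ shortest paths, which leads to $n^{O(m)}$ states. The spanner is used only to reduce this number. It provides a fixed hierarchy of cells with few boundary edges, and we round the ends of the shortest paths to small cells. This leaves $(L\eps^{-1}\log n)^{O(1)}$ choices for each path. Thus $L$ moves from the exponent of the running time to its base.

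\paragraph{Our Lower Bound}
Here we follow Marx~\cite{Marx07}. A PCP of nearly linear size gives an instance of size $N$ with an additive gap of $\Omega(N)$. Making it planar squares the size and preserves the additive gap.

\paragraph{Organization}
Section~\ref{sec:prel} collects the known results that we use. Theorem~\ref{thm:main} is proved in Section~\ref{sec:alg} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prel}

We treat both problems together. A \emph{solution} is a multiset $F$ of edges such that all terminals lie in one component of $(V(G),F)$. For {\pSTSP} we also require all degrees to be even. We never need more than two copies of an edge. The minimum weight of a solution is $\opt$. We will repeatedly \emph{fix parities along a tree}: if $Y$ is a set of vertices of a tree and $|Y|$ is even, then one can take each edge of the tree once or twice so that exactly the vertices of $Y$ get odd degree.

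We write $\delta(C)$ for the set of edges with exactly one endpoint in $C$. Plane graphs are drawn on the sphere, and all drawings and curves are piecewise linear. The dual of a connected plane graph $G$ is $G^*$, and we identify each edge with its dual edge. The edges used an odd number of times by a closed walk of $G^*$ form a cut of $G$. Deleting the edges of a forest of $G$ leaves $G^*$ connected.

\paragraph{Spanners}
Any spanner of polynomial lightness suffices for us.

\begin{theorem}[\cite{Klein06,BKM,PPSL}]\label{thm:spanner}
Given a planar instance of {\pST} or {\pSTSP} and $\eps\in(0,\frac12]$, one can compute in time $(n/\eps)^{O(1)}$ a connected subgraph of weight at most $\eps^{-O(1)}\opt$ that contains a solution of weight at most $(1+\eps)\opt$.
\end{theorem}

For {\pSTSP} this is the subset spanner of~\cite{Klein06}. For {\pST} it combines two results. Borradaile et al.~\cite{BKM} compute a \emph{mortar graph} of weight $O(\opt/\eps)$ that contains $T$ and cuts $G$ into \emph{bricks} of total perimeter $O(\opt/\eps)$. By their Structure Theorem, some solution of weight $(1+O(\eps))\opt$ consists of mortar edges and at most $\theta=\eps^{-O(1)}$ trees per brick, each connecting a set of boundary vertices. For a brick of perimeter $\ell$ and $\eta>0$, Pilipczuk et al.~\cite[Theorem 1.7]{PPSL} compute in time $(n/\eta)^{O(1)}$ a subgraph of weight $\eta^{-O(1)}\ell$ that preserves the optimal Steiner tree weight of every set of boundary vertices up to an additive $\eta\ell$. Adding these subgraphs to the mortar graph, with $\eta=\eps^2/\theta$, and rescaling $\eps$ gives the theorem.

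\paragraph{Treewidth and Balanced Curves}
We need two facts about the treewidth $\tw$ of planar graphs.

\begin{theorem}[\cite{DFHT}]\label{thm:dom}
A planar graph with a dominating set of size $k$ has treewidth $O(\sqrt k)$.
\end{theorem}

\begin{theorem}[\cite{ST}; see also~\cite{DPBF,MP}]\label{thm:noose}
Let $G$ be a connected plane multigraph without loops and bridges in which at least two edges are marked. There is a simple closed curve that meets the drawing only in $O(\tw(G))$ vertices and has at most two thirds of the marked edges on each side.
\end{theorem}

The curve belongs to a balanced edge of a sphere-cut decomposition, whose width is the branchwidth of $G$.

\section{Approximation Scheme for {\pPST} and {\pTSP}}\label{sec:alg}

In this section we prove Theorem~\ref{thm:main}. Most of the work goes into the following lemma, which holds for both problems.

\begin{lemma}\label{lem:main}
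Let $m,p\ge2$ be integers. Let $H$ be a connected subcubic plane graph with $N$ vertices, unit weights and terminals $T$, such that $H^*$ has radius at most $p+1$. A solution of weight
\[
(1+O(1/m))\,\opt+O(m|T|+N/p)
\]
can be found in time $(mp\log N)^{O(m)}N^{O(1)}$.
\end{lemma}

The theorem follows from the lemma by the slicing argument of Klein~\cite{Klein08}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:spanner} we may assume that $G$ is connected and $\omega(G)\le L\cdot\opt$ with $L=\eps^{-O(1)}$. Let $m=\lceil1/\eps\rceil$ and $p=\lceil L/\eps\rceil$.

The \emph{level} of a face is its distance in $G^*$ from a fixed face. Let $E_i$ be the set of edges between levels $i$ and $i+1$. Choose $q$ such that the sets $E_i$ with $i\equiv q\pmod p$ have total weight at most $\omega(G)/p$, and change the weights of their edges to zero. Restoring them later costs at most $2\eps\cdot\opt$. For $i\equiv q$, every component of $G^*$ restricted to the levels above $i$ has a connected complement. It is therefore bounded by a cycle of $G$, and this cycle has weight zero. These components form a laminar family.

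A cycle of weight zero divides an instance into two graphs, both containing the cycle. If one of them contains all terminals, we discard the other. Otherwise every solution meets the cycle, and we make one vertex of the cycle a terminal in both. In either case the optimum is the sum of the remaining optima: a solution that meets the cycle can be restricted to one side and completed along the cycle at no cost. We divide along all our cycles. This gives $O(n)$ independent instances $G_j$ with $\sum_j\omega(G_j)\le\omega(G)$. Each $G_j^*$ has radius at most $p+1$, as witnessed by the exterior of its outer cycle or by the fixed face.

Consider an instance $G_j$ of positive weight. Replace each vertex of degree more than three by a path of weight zero that takes over the incident edges in their cyclic order. Let $u=\omega(G_j)/(mpn)$, and replace each edge $e$ by a path of $\lfloor\omega(e)/u\rfloor+1$ unit edges. Neither step increases the radius of the dual. The resulting graph $H$ has $N=O(mpn)$ vertices, and $u\cdot\opt(H)\le\opt(G_j)+O(nu)$. A solution in $H$ with $x$ edges gives one in $G_j$ of weight at most $ux$. Hence Lemma~\ref{lem:main} yields a solution for $G_j$ of weight
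\[
(1+O(\eps))\,\opt(G_j)+O(mnu)=(1+O(\eps))\,\opt(G_j)+O(\omega(G_j)/p).
\]
The sum over all $j$ is $(1+O(\eps))\opt$, and we rescale $\eps$ by a constant. For the running time, the inequality $x^k\le k^ke^x$ shows that $(\log N)^{O(m)}\le m^{O(m)}N^{O(1)}$.
\end{proof}

We now turn to Lemma~\ref{lem:main} and fix its input, with $|T|\ge2$. Distances are measured in $H$. Order $V(H)$ so that the terminals come first, and let $t_1$ be the first terminal. Compute a $2$-approximate Steiner tree $K$. For the analysis, let $F^*$ be an optimal solution and let $U$ be the subgraph formed by $K$ and $F^*$. Then $U$ is connected and $|E(U)|\le3\,\opt$.

\subsection{Terminal Sets with Short Descriptions}

We break ties between paths of equal length by giving the $i$-th edge the length $1+2^{-i}$. The resulting unique shortest paths are called \emph{canonical}. They are closed under taking subpaths and under reversal.

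For a directed path $Q$, let $\comb(Q)$ be the sequence of edges that leave $Q$ on its left at an internal vertex. There is at most one for each internal vertex. These are the edges crossed by a curve that runs just left of $Q$, so $\comb(Q)$ is a walk in $H^*$.

For an edge $e$, define $\chi_e\in\mathbb F_2^T$ by $\chi_e(t)=1$ if and only if $e$ lies on the path of $K$ from $t_1$ to $t$. In particular, $\chi_e=0$ if $e\notin E(K)$. For a sequence $\sigma$ of edges, let $\chi_\sigma$ be the sum of their vectors.

\begin{definition}[Simple set]
Let $C\subseteq V(H)$. A \emph{$C$-atom} is a vector $\chi_e$ where $e$ has an endpoint in $C$, or a vector $\chi_{\comb(Q)}$ where $Q$ is a canonical path with both ends in $C$. A set $A\subseteq T$ is \emph{$(h,C)$-simple} if its indicator vector is the sum of a constant vector and at most $h$ $C$-atoms.
\end{definition}

It is convenient to describe the patched solution as an abstract graph. A \emph{network} is a connected multigraph $S$ with $T\subseteq V(S)$, together with a map $\phi\colon V(S)\to V(H)$ that fixes $T$. For {\pSTSP}, all its degrees must be even. We call its vertices \emph{nodes}. An edge $uv$ of $S$ costs $\dist(\phi(u),\phi(v))$.

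\begin{lemma}[Structure lemma]\label{lem:structure}
There is a network $S$ of cost $(1+O(1/m))\opt+O(m|T|)$ and a rooted tree of height $O(m\log N)$ with the following properties. Each vertex of the tree has at most two children. It carries a set $Z\subseteq V(S)$, called a \emph{cluster}, and a nonempty connected subgraph $H_Z$ of $H$ with $\phi(Z)\subseteq V(H_Z)$. Moreover:
\begin{enumerate}[(a)]
\item the root cluster is $V(S)$, each inner cluster is the disjoint union of its children, and each leaf cluster contains at most one terminal;
\item $O(m)$ edges of $S$ leave each cluster;
\item $Z\cap T$ is $(O(m),V(H_Z))$-simple for each cluster $Z$;
\item each edge of $H$ lies in $H_Z$ for $O(m\log^2N)$ clusters $Z$.
\end{enumerate}
\end{lemma}

We prove this lemma in Sections~\ref{sec:centers}--\ref{sec:recursion}. The algorithm follows in Sections~\ref{sec:gates} and~\ref{sec:dp}.

\subsection{Few Balls Are Not Lined Up}\label{sec:centers}

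The \emph{scales} are the numbers $1,10,100,\dots$, up to the first one that exceeds $|E(U)|$.

\begin{lemma}\label{lem:centers}
For each scale $\rho$ there are a set $V_\rho\subseteq V(H)$ of \emph{centers} and a subset $B_\rho\subseteq V_\rho$ of \emph{bad} centers as follows. Let $\Gamma_\rho$ be the graph on $V_\rho$ that joins centers at distance at most $7\rho$.
\begin{enumerate}[(i)]
\item Every vertex of $U$ is within distance $3\rho$ of $V_\rho$.
\item Every component of $\Gamma_\rho-B_\rho$ has treewidth $O(1)$ and has $O(1)$ neighbors in $B_\rho$.
\item $\sum_\rho\rho|B_\rho|=O(|E(U)|)$, and $|B_\rho|\le1$ at the largest scale.
\end{enumerate}
\end{lemma}

\begin{proof}
We process the scales in increasing order. We maintain a rooted tree $J$ with a map to $V(H)$ that sends adjacent nodes to equal or adjacent vertices. Initially $J$ is a spanning tree of $U$. At the start of round $\rho$, every vertex of $U$ will be within distance $\rho$ of the image of $J$. Each round pays for its bad centers by shortening $J$.

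\emph{Trimming.} Let $J'$ be the subtree formed by the root and all nodes that have a descendant at tree distance $\rho$. Every node of $J$ is within tree distance $\rho$ of $J'$. If $J'$ has $\ell$ leaves other than the root, then it has at least $\ell\rho$ fewer edges than $J$. Call the root and the nodes of degree other than two in $J'$ \emph{special}. There are at most $2\ell+1$ of them.

\emph{Contacts.} A node $x$ of $J'$ is a \emph{contact} if it has a \emph{partner}: a node of $J'$ at tree distance more than $8\rho$ whose image is within distance $7\rho$ of the image of $x$. Let $P$ be a maximal set of contacts that have tree distance more than $16\rho$ from each other and more than $8\rho$ from all special nodes. Fix a partner for each $x\in P$.

\emph{Centers.} The special nodes and $P$ cut $J'$ into at most $2\ell+|P|$ paths, which we call \emph{threads}. As centers we take the special nodes, the nodes of $P$, and every $\rho$-th node of each thread. Their images satisfy~(i). A center is bad if it is within tree distance $16\rho$ of a special node or of $P$. So there are $O(\ell+|P|+1)$ bad centers.

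By the maximality of $P$, a center that is not bad is not a contact. Its neighbors in $\Gamma_\rho$ are therefore among the eight centers before it and the eight after it on its thread. The centers of a thread that are not bad are consecutive. They induce a graph of treewidth at most $8$ and have at most $16$ further neighbors, all of them bad. This proves~(ii). If several centers have the same image, we keep just one of them, which preserves~(i) and~(ii).

\emph{Shortening.} For $x\in P$, let $I_x$ be the path formed by the nodes within tree distance $8\rho$ of $x$. These paths are disjoint and contain no special node. Draw an arc from $x$ to $y$ if the partner of $x$ lies on $I_y$. This digraph has no loops and has out-degree at most one, so it has an independent set $P'$ with $|P'|\ge|P|/3$. For each $x\in P'$ in turn, join $x$ to its partner by a new path of at most $7\rho$ edges, mapped to a shortest path of $H$. The resulting cycle contains one half of $I_x$. Delete the $8\rho$ edges and the internal nodes of this half. By independence, the other paths $I_y$ with $y\in P'$ and their partners are still present, and no new path is attached to any such $I_y$. Each step thus gives a tree with at least $\rho$ fewer edges.

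The final tree is the next $J$. Every vertex of $U$ is within distance $\rho+\rho+8\rho=10\rho$ of its image, as required. The round has saved at least $\rho(\ell+|P|/3)$ edges, and all savings add up to at most $|E(U)|$. The scales themselves add up to $O(|E(U)|)$. This gives the sum in~(iii). At the largest scale, $J'$ consists of the root alone.
\end{proof}

\subsection{Splitting a Region}

A \emph{region} is obtained from the sphere by removing open disks with disjoint closures, its \emph{holes}. Boundaries of regions are in general position: they avoid the vertices of $H$ and the midpoints of its edges, and they cross edges transversally.

An arc in general position is a \emph{fence} if it crosses $U$ at most once, or if it runs along a canonical path $Q$ in the following sense. The edges of $U$ that it crosses are, in order, exactly the edges of $U$ in a contiguous part of $\comb(Q)$, and each is crossed in the half next to the vertex where it leaves $Q$. We call $Q$ the \emph{support} of the fence; fences of the first kind have empty support. The ends of a fence do not lie on $H$. Note that cutting a fence at a point outside $H$ gives two fences.

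\begin{lemma}\label{lem:split}
Let $R$ be a region with $\kappa$ holes that contains a terminal, and let $\rho$ be a scale with $|B_\rho\cap R|\le m^2$. Let $\Pi$ be a finite set of at least two items that are all vertices of $H$ in $R$, or all boundary points of $R$ outside $H$, or all holes of $R$. Then there is a simple closed curve $\gamma$ in general position that meets each hole in at most one arc, such that:
\begin{enumerate}[(i)]
\item each side of $\gamma$ contains at most $\frac23|\Pi|$ items, where a hole met by $\gamma$ counts for neither side and all other items avoid $\gamma$;
\item $\gamma\cap R$ consists of $O(m+\kappa)$ fences, whose supports are edge-disjoint, lie in $R$, and have length at most $3\rho$ each.
\end{enumerate}
\end{lemma}

\begin{proof}
From each vertex of $U$ in $R$, follow the canonical path to the nearest center of $V_\rho$, using the perturbed lengths to break ties. Stop at the center or at the first point on the boundary of $R$. We call these paths \emph{spokes}. They have length at most $3\rho$, and their union is a forest.

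Take the union of the spokes and $U\cap R$, and regard each hole as a single vertex. Call this plane multigraph $G_R$. The spokes partition its vertices into trees, each containing exactly one center or exactly one hole. Contract these trees. If an edge joins the trees of two centers, then the centers are at distance at most $6\rho+1\le7\rho$. So after deleting the holes, loops and parallel edges, the contracted graph is a planar subgraph $\Gamma$ of $\Gamma_\rho$ with at most $m^2$ bad centers.

\begin{claim}
$\tw(\Gamma)=O(m)$.
\end{claim}
\begin{proof}
Contract each component of $\Gamma-B_\rho$ to a vertex, omitting those without neighbors. The bad centers dominate the resulting planar graph, so by Theorem~\ref{thm:dom} it has a tree decomposition of width $O(m)$. In every bag, replace each contracted vertex by its $O(1)$ neighbors. Now the neighborhood of each component lies in one bag. We attach to this bag a decomposition of the component of width $O(1)$, with the neighborhood added to all of its bags.
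\end{proof}

Add dummy edges to $G_R$ between different components until it is connected. Then give each item its own pendant dummy edge. For a vertex of $G_R$ or a hole, this edge leads to a new leaf. For a boundary point, it leaves the hole at that point. Any other item lies in a face of $G_R$, and we join it to a vertex of that face. Contract the trees as before, subdivide every edge once, and add a dummy parallel copy of every edge. The result has no loops or bridges and has treewidth $O(m+\kappa)$. For each item, mark the half of its dummy edge that is incident with the item. Apply Theorem~\ref{thm:noose}.

Now undo the contractions. Where the curve passed through a contracted tree, let it follow the path of the tree between the place where it arrives and the place where it leaves. If this path contains a hole, the curve crosses the hole in one arc. The curve is still simple, and every uncontracted edge stays on its side. Hence at most $\frac23|\Pi|$ items lie strictly on each side. Inside $R$, the curve meets $U$ only in $O(m+\kappa)$ isolated points and along $O(m+\kappa)$ disjoint tree paths. Each tree path consists of at most two subpaths of spokes.

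Finally, we push the curve slightly off $H$. We divide it into two arcs, and push one to the left and the other to the right. If the items are vertices, the choice of the two arcs lets us send any desired number of the items on the curve to either side. This gives~(i), since $2\lfloor\frac23|\Pi|\rfloor\ge|\Pi|$. Along a subpath of a spoke, the pushed curve crosses exactly the comb of this subpath or of its reverse. There are $O(1)$ further crossings with $U$ near each end of a subpath, each isolated point and each of the two division points, because $H$ is subcubic. Each such crossing gets its own fence. This gives~(ii).
\end{proof}

The curve $\gamma$ splits $R$ into two regions. Each of them keeps the holes that lie entirely on its side and gets one new hole, formed by the other side together with the holes met by $\gamma$.

\subsection{Proof of the Structure Lemma}\label{sec:recursion}

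\begin{proof}[Proof of Lemma~\ref{lem:structure}]
We first decompose the sphere, then patch $F^*$ along the fences, and then define the clusters.

\paragraph{The Recursion}
We start from the whole sphere and split every region with at least two terminals by Lemma~\ref{lem:split}. Call the fences produced by the lemma \emph{primary}. The boundary of each region is divided into subarcs of primary fences, its \emph{boundary fences}, and we call their ends \emph{posts}. A split cuts the old boundary fences only at the at most $2\kappa$ points where $\gamma$ meets the old boundary.

For a region $R$ we use the smallest scale $\rho=\rho(R)$ with $|B_\rho\cap R|\le m^2$. This scale exists by Lemma~\ref{lem:centers}(iii), and it cannot increase from a region to a child. The set $\Pi$ depends on the depth of $R$ modulo $4$:
\[
0:\ T\cap R,\qquad 1:\ \text{the holes},\qquad 2:\ \text{the posts},\qquad 3:\ B_{\rho/10}\cap R.
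\]
If this set is undefined or has fewer than two elements, we use $T\cap R$ instead.

The recursion has depth $O(\log N)$. There are fewer than $|T|$ splits at depths $0$ modulo $4$, and hence $O(|T|)$ splits in all. A split adds at most one hole, and every fourth split first reduces the number of holes to two thirds (or there was at most one). So there are never more than $12$ holes. In the same way, every region has $O(m)$ posts, and therefore $O(m)$ boundary fences.

\begin{claim}\label{clm:length}
The supports of all primary fences have total length $O(\opt/m+m|T|)$.
\end{claim}
\begin{proof}
A split at scale $\rho$ contributes $O(m\rho)$, so the splits at scale $1$ contribute $O(m|T|)$. Fix a scale $\rho>1$ and let $B=B_{\rho/10}$. By minimality, every region with $\rho(R)=\rho$ contains more than $m^2$ points of $B$. The topmost such regions have disjoint interiors, so there are at most $|B|/m^2$ of them. When such a region is split at a depth $3$ modulo $4$, both children get at least $m^2/3$ points of $B$. Hence this happens at most $3|B|/m^2$ times. Every other split at scale $\rho$ lies at most three levels below a region of one of these two kinds. So there are $O(|B|/m^2)$ splits at scale $\rho$, and they contribute $O(\rho|B_{\rho/10}|/m)$. Now sum over $\rho$ using Lemma~\ref{lem:centers}(iii).
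\end{proof}

\paragraph{The Network}
Cut $U$ at every point $x$ where a primary fence crosses it. This replaces $x$ by two nodes $x'$ and $x''$, one on either side of the fence, and it cuts the edges of $U$ into \emph{pieces}. Let $\phi$ fix the vertices of $U$. Let it map $x'$ and $x''$ to the endpoint of the crossed edge whose half contains $x$. For each primary fence with crossings $x_1,\dots,x_j$ in this order, add the two \emph{rails} $x_1'\cdots x_j'$ and $x_1''\cdots x_j''$, one on each side, and the \emph{link} $x_1'x_1''$. The resulting graph $S^+$ is connected.

Of the pieces of an edge, the one containing the midpoint costs $1$ and the others cost $0$. Links cost $0$. A rail costs at most the length of the support of its fence.

To obtain $S$, take every piece with the multiplicity that its edge has in $F^*$, add all rails and links, and keep the component containing the terminals. For {\pSTSP}, we first fix parities along the tree formed by the rails and the link of each primary fence. This is possible because $x'$ and $x''$ are incident with equally many pieces. By Claim~\ref{clm:length}, $S$ has the required cost.

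\paragraph{The Clusters}
A node of $S^+$ \emph{belongs} to a region if its incident pieces lie in that region. A \emph{part} of a region $R$ is a component of the subgraph of $S^+$ induced by the nodes belonging to $R$.

The nodes belonging to $R$ on one boundary fence form a subpath of a rail, so they lie in a single part. Rails and links created when splitting $R$ or one of its descendants have all their nodes in $R$. Hence an edge of $S^+$ can leave $R$ only at the first or last node of a boundary fence. It follows that $O(m)$ edges leave $R$. Since $S^+$ is connected, $R$ has $O(m)$ parts.

The parts of all regions form a tree of height $O(\log N)$. Each part of a split region is a union of $j=O(m)$ parts $Z_1,\dots,Z_j$ of the two child regions. We make the tree binary by inserting the partial unions $Z_1\cup\dots\cup Z_i$. The clusters are the intersections of all these sets with $V(S)$. Properties~(a) and~(b) follow.

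For a part $Z$, let $H_Z$ consist of $\phi(Z)$, the edges of $U$ whose midpoint piece lies in $Z$, and the subpaths of supports that correspond to rail edges within $Z$. This graph is connected. A partial union uses the graph of the part that it helps to build. Fix an edge $e$ of $H$. At each depth of the recursion, $e$ lies in the support of at most one primary fence, by Lemma~\ref{lem:split}(ii). So $e$ corresponds to $O(\log N)$ edges of $S^+$. Each of these lies in $O(\log N)$ parts, and each part has $O(m)$ partial unions. This proves~(d).

For~(c), let $Z$ be a part of $R$ and walk along $K$ from $t_1$ to a terminal. At a crossing $x$ in the interior of $R$, the nodes $x'$ and $x''$ lie in the same part. So we enter or leave $Z$ exactly when we cross a boundary fence of $R$ whose nodes lie in $Z$. Up to a constant vector, the indicator vector of $Z\cap T$ is therefore the sum of $\chi_e$ over all crossings of these fences with edges $e$ of $U$. A fence with one crossing contributes one atom. Consider a fence with several crossings and support $Q$. Let its first and last crossings lie on edges $e$ and $e'$, and let $\phi$ map them to $a$ and $b$. It contributes
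\[
\chi_e+\chi_{\comb(Q[a,b])}+\chi_{e'},
\]
because edges outside $U$ have zero vectors. Since $a,b\in V(H_Z)$, these are three $V(H_Z)$-atoms. For a partial union we add up the vectors of its parts. They involve $O(m)$ fences in total, and all the relevant nodes lie in the part being built.
\end{proof}

\subsection{Cells and Gates}\label{sec:gates}

There are $O(N^2)$ atoms, which is too many for our purpose. We now use the small radius of $H^*$ to identify atoms that are almost equal.

\begin{lemma}\label{lem:cells}
In polynomial time one can compute a binary tree of height $O(\log N)$ of vertex sets, called \emph{cells}, such that the root is $V(H)$, the leaves are singletons, and each inner cell is the disjoint union of its two children. For each cell $C$, the graph $H[C]$ is connected, $H-C$ has at most four components, and $|\delta(C)|=O(p)$.
\end{lemma}

\begin{proof}
Take a spanning tree of $H^*$ of height at most $p+1$. The remaining edges form a spanning tree $\cT$ of $H$. The cut defined by an edge of $\cT$ is a fundamental cycle of $H^*$, so it has at most $2p+3$ edges. It therefore suffices to make every cell a subtree of $\cT$ that is left by at most four edges of $\cT$.

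We split a cell by deleting one of its tree edges. Recall that $\cT$ is subcubic. If at most three tree edges leave the cell, we choose an edge that leaves at most three quarters of the vertices on each side. If four tree edges leave it, we choose an edge that separates two of them from the other two. Both children are then left by three tree edges.
\end{proof}

Let $s=\lceil m^2p^2\log^3N\rceil$. The \emph{gates} of a cell $C$ are the maximal cells $D\subseteq C$ with $|D|\le\max\{1,|C|/s\}$. They partition $C$, and each has a spanning tree with at most $|C|/s$ edges. At each depth, fewer than $s$ cells inside $C$ have more than $|C|/s$ vertices. Hence $C$ has $O(s\log N)$ gates. The \emph{representative} of a gate is its first vertex in our order. If the gate contains a terminal, then its representative is a terminal.

\begin{lemma}\label{lem:walks}
Let $D$ be a cell. As $\sigma$ ranges over the walks in $H^*$ all of whose edges have an endpoint in $D$, the restriction of $\chi_\sigma$ to $T\setminus D$ takes $O(p^2)$ values.
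\end{lemma}

\begin{proof}
Let $E_D$ be the set of edges with an endpoint in $D$. Call two faces incident with $E_D$ \emph{equivalent} if they are joined in $H^*$ by a path within $E_D\setminus E(K)$.

We claim that there are $O(p)$ classes. Fix a face $f_0$. From any face incident with $E_D$, follow a path to $f_0$ in the connected graph $H^*-E(K)$ for as long as it uses edges of $E_D$. We stop at $f_0$, or at a face whose boundary walk has vertices both in and outside $D$. A face of the second kind is incident with $\delta(D)$. So there are at most $2|\delta(D)|+1$ classes.

Suppose that $\sigma$ and $\sigma'$ have equivalent first faces and equivalent last faces. Join them to a closed walk by two paths within $E_D\setminus E(K)$. The edges that this walk uses an odd number of times form a cut $\delta(W)\subseteq E_D$. Hence $\chi_\sigma+\chi_{\sigma'}$ is the indicator vector of $W\cap T$ or of its complement. This vector is constant on each of the at most four components of $H-D$. Each pair of classes thus accounts for at most $16$ restrictions.
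\end{proof}

\begin{lemma}\label{lem:family}
Given a cell $C$ and $h\ge1$, one can compute in time $(ps\log N)^{O(h)}N^{O(1)}$ a family $\cA(C)$ of $(ps\log N)^{O(h)}$ subsets of $T$, including $\emptyset$ and $T$, with the following property. For each $(h',C)$-simple set $A$ with $h'\le h$, there are a set $\tilde A\in\cA(C)$ with $\tilde A\subseteq A$ and at most $2h'$ gates of $C$, such that every terminal of $A\setminus\tilde A$ lies in one of these gates and is not its representative.
\end{lemma}

\begin{proof}
To an atom $\chi_e$ we assign a gate containing an endpoint of $e$. To an atom $\chi_{\comb(Q)}$ we assign the gates $D$ and $D'$ containing the ends of $Q$. The \emph{type} of an atom consists of its gates and its restriction to the terminals outside them.

There are $(ps\log N)^{O(1)}$ types. For edges, and for paths contained in one gate, this follows from Lemma~\ref{lem:walks}. For any other path $Q$, let $a$ be the last vertex of its longest prefix within $D$, and let $b$ be the first vertex of its longest suffix within $D'$. Then $a$ precedes $b$, and $a$ and $b$ are incident with $\delta(D)$ and $\delta(D')$, respectively. Since $Q[a,b]$ is canonical, there are $O(p^2)$ possibilities for it. The rest of $\comb(Q)$ consists of two walks in $H^*$, whose edges have an endpoint in $D$ and in $D'$, respectively. By Lemma~\ref{lem:walks}, each of them contributes $O(p^2)$ possibilities.

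We find all types by listing the $O(N^2)$ atoms. A member of $\cA(C)$ is specified by at most $h$ types, a constant vector, and one bit for each of their gates. Outside these gates, its indicator vector is the sum of the constant vector and the types. Inside a gate it contains at most the representative, as told by the bit. For a simple set $A$, use the types of its atoms and let the bits agree with $A$.
\end{proof}

\subsection{The Dynamic Program}\label{sec:dp}

Our subproblems are a variant of the Block Steiner Forests of~\cite{KNL}.

\begin{definition}[State]
A \emph{state} $(A,X,\pi,Y)$ consists of sets $A\subseteq T$ and $Y\subseteq X\subseteq V(H)$ and a partition $\pi$ of $X$. A multiset $F$ of edges \emph{realizes} it if in $(V(H),F)$
\begin{enumerate}[(a)]
\item the vertices of each block of $\pi$ lie in a common component,
\item each terminal of $A$ is connected to a vertex of $X$ or to an earlier terminal, and
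\item the set of vertices of odd degree is $Y$.
\end{enumerate}
For {\pST} we omit $Y$ and all conditions on it.
\end{definition}

The second option in~(b) lets us dispose of all terminals of a gate but one by buying the gate. If $F$ realizes the \emph{final state} $(T,\{t_1\},\{\{t_1\}\},\emptyset)$, then by induction along the order every terminal is connected to $t_1$. So $F$ is a solution.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $h=cm$ for a sufficiently large constant $c$. For a cell $C$, a \emph{$C$-state} is a state in which $A\in\cA(C)$ and $X$ consists of at most $h$ representatives of gates of $C$. A \emph{rule} consists of
\begin{itemize}
\item cells $C_i$ and $C_i$-states $(A_i,X_i,\pi_i,Y_i)$ for $i=0,1,2$,
\item a set $\cD$ of at most $h$ gates of these cells, and
\item a multiset $M$ of at most $h$ pairs of representatives of gates of these cells.
\end{itemize}
Its \emph{auxiliary graph} has as vertices $X_0\cup X_1\cup X_2$ and the ends of the pairs. Its edges are the pairs of $M$ and a clique on each block of $\pi_1$ and of $\pi_2$. The rule is \emph{valid} if:
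\begin{enumerate}[(1)]
\item in the auxiliary graph, each block of $\pi_0$ lies in one component and each component meets $X_0$;
\item each terminal of $A_0$ lies in $A_1\cup A_2$, or is a vertex of the auxiliary graph, or lies in a gate of $\cD$ without being its representative;
\item $Y_0$ is the symmetric difference of $Y_1$, $Y_2$ and the set of vertices of odd degree in $M$.
\end{enumerate}
To \emph{apply} the rule to realizations $F_1$ and $F_2$ of states $1$ and $2$, take their sum, add a shortest path for each pair of $M$, and add two copies of a spanning tree of each gate of $\cD$.

The algorithm stores the smallest multiset found so far for each state. Initially only the empty state has an entry, namely the empty multiset. In each of $O(m\log N)$ rounds, it applies every valid rule to the stored entries and offers the result to state $0$ of the rule. It returns the entry of the final state.

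\paragraph{Running Time}
There are $O(N)$ cells. By Lemma~\ref{lem:family}, each triple of cells gives $(hps\log N)^{O(h)}=(mp\log N)^{O(m)}$ rules. Each rule is checked and applied in time polynomial in $N$ and $m$.

\paragraph{Correctness: Feasibility}
After applying a valid rule, vertices in the same component of the auxiliary graph are connected. Every terminal of a gate of $\cD$ other than the representative is connected to the representative, which is an earlier terminal. Doubled trees do not change parities. By (1)--(3), the result realizes state $0$. Hence the output is a solution.

\paragraph{Correctness: Approximation}
Take the network $S$ and the clusters of Lemma~\ref{lem:structure}. For a cluster $Z$, let $C_Z$ be the smallest cell containing $V(H_Z)$. Put $g_Z=|C_Z|/s$ if $|C_Z|\ge2$, and $g_Z=0$ otherwise. For $u\in Z$, let $r_Z(u)$ be the representative of the gate of $C_Z$ that contains $\phi(u)$. Then $\dist(\phi(u),r_Z(u))\le g_Z$, and $r_Z(t_1)=t_1$ if $t_1\in Z$.

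A node of $Z$ is a \emph{portal} of $Z$ if it is $t_1$ or is incident with an edge leaving $Z$. As $S$ is connected, every component of $S[Z]$ contains a portal. We associate a $C_Z$-state $(A,X,\pi,Y)$ with $Z$:
\begin{itemize}
\item $A$ is the subset of $Z\cap T$ given by Lemma~\ref{lem:family}, and $\cD_Z$ is the accompanying set of gates. For the root we take $A=T$.
\item $X$ is the image of the portals under $r_Z$.
\item $\pi$ is the finest partition that puts $r_Z(u)$ and $r_Z(v)$ in one block whenever $u$ and $v$ are portals in the same component of $S[Z]$.
\item $Y$ consists of those $x$ for which an odd number of edges leave $Z$ at nodes $u$ with $r_Z(u)=x$.
\end{itemize}
The root gets the final state. We give a valid rule for each cluster.

Let $Z$ have children $Z_1$ and $Z_2$; a missing child is replaced by the empty state. For each edge $uv$ of $S$ with $u\in Z_1$ and $v\in Z_2$, put the pair $r_{Z_1}(u)r_{Z_2}(v)$ in $M$. For each edge leaving $Z$ at a node $u\in Z_i$, put the pair $r_{Z_i}(u)r_Z(u)$ in $M$. Let $\cD=\cD_{Z_1}\cup\cD_{Z_2}$. All vertices of the auxiliary graph that come from one component of $S[Z]$ are connected, and this component has a portal of $Z$. This gives~(1). Condition~(2) follows from Lemma~\ref{lem:family}, as $A\subseteq Z_1\cup Z_2$. For~(3), the contribution of an edge to $Y_i$ cancels against one end of its pair, so only the ends $r_Z(u)$ remain. The rule adds at most the cost of the edges between $Z_1$ and $Z_2$, plus $O(m)(g_Z+g_{Z_1}+g_{Z_2})$.

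Let $Z$ be a leaf. Take a minimal forest in $S[Z]$ that, within each component, connects the portals and the terminal, if there is one. Cutting it at these nodes and at its branching nodes gives $O(m)$ paths. For {\pSTSP}, the remaining edges of $S[Z]$ have odd degree only at $O(m)$ nodes. They contain edge-disjoint paths that pair up these nodes, and we add those paths. For each path, with ends $u$ and $v$, put the pair $r_Z(u)r_Z(v)$ in $M$. Let $\cD$ contain the gate of the terminal, and let states $1$ and $2$ be empty. This rule is valid, and it adds at most the cost of $S[Z]$ plus $O(m)g_Z$.

Each edge of $S$ is charged once. By induction on the height, the output has weight at most the cost of $S$ plus $O(m)\sum_Zg_Z$. To bound the sum, fix a cell $C$ with $|C|\ge2$. If $C_Z=C$, then the connected graph $H_Z$ meets both children of $C$, so it contains one of the $O(p)$ edges between them. By Lemma~\ref{lem:structure}(d), this holds for $O(pm\log^2N)$ clusters. The sizes of all cells add up to $O(N\log N)$. Therefore
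\[
m\sum_Zg_Z=O\!\left(\frac{pm^2N\log^3N}{s}\right)=O(N/p).\qedhere
\]
\end{proof}

\section{Lower Bound}\label{sec:lower}

We reduce from vertex cover, in a way related to the reduction of Garey and Johnson~\cite{GJ}. Let $\tau(G)$ be the minimum size of a vertex cover of $G$.

\begin{lemma}\label{lem:vc}
Given a plane graph $G$ with $e\ge1$ edges and $f$ faces, one can construct in polynomial time an instance of {\pPST} with unit weights and optimum $e+f+\tau(G)-1$.
\end{lemma}

\begin{proof}
Subdivide each edge by a terminal. Place a terminal in each face and join it to the original vertices on that face. The terminal of an edge is adjacent only to the two endpoints, so the original vertices in any Steiner tree form a vertex cover. Conversely, a vertex cover contains, for each edge, a vertex adjacent to the terminal of that edge and to the terminals of both its faces. As the dual graph is connected, the cover and the terminals induce a connected graph. A tree has one edge fewer than it has vertices, and the lemma follows.
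\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take a formula with $M$ clauses. Dinur's PCP theorem~\cite{Dinur} and the linear-size reduction of Papadimitriou and Yannakakis~\cite{PY} turn it, in polynomial time, into a 3-CNF formula with $N=M\log^{O(1)}M$ clauses in which each variable occurs at most $d$ times. If the original formula is satisfiable, so is the new one. Otherwise every assignment violates at least $\alpha N$ clauses. Here $d$ and $\alpha>0$ are constants. Let $v=O(N)$ be the number of variables.

Build the usual graph with an edge between the two literals of each variable, a triangle for each clause, and an edge from each triangle vertex to its literal. If the formula is satisfiable, this graph has a vertex cover of size $v+2N$. Conversely, a cover of size $v+2N+j$ fully contains at most $j$ of the variable edges and triangles. Setting one covered literal of each variable to true then violates at most $dj$ clauses. So in the unsatisfiable case, $\tau\ge v+2N+\alpha N/d$.

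Draw the graph with $O(N^2)$ crossings and replace each by the crossover gadget of Garey et al.~\cite{GJS}, which has constant size and increases $\tau$ by exactly $13$. Then apply Lemma~\ref{lem:vc}. We obtain an instance of size $O(N^2)$ and a number $k=O(N^2)$ such that $\opt\le k$ in the satisfiable case and $\opt\ge k+\alpha N/d$ otherwise. An approximation scheme with a suitable $\eps=\Theta(1/N)$ tells the two cases apart. It takes time $2^{O(N^{1-\delta})}\le2^{O(M^{1-\delta/2})}$.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}

We have shown that {\pST} and {\pSTSP} in weighted planar graphs can be $(1+\eps)$-approximated in time $2^{O((1/\eps)\log(1/\eps))}n^{O(1)}$, and that a smaller power of $1/\eps$ for {\pST} would give much faster algorithms for {\pSAT} than are known. The key step was to separate the unknown solution and to pay only at the places and scales where it does not look like a path.

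Two questions are left open by our running time. First, can the factor $\log(1/\eps)$ be removed, as in the Euclidean plane~\cite{KNW}? It is not present in Lemma~\ref{lem:structure}; it comes from enumerating the states. Second, can the same dependence on $\eps$ be combined with a near-linear dependence on $n$?

It would also be interesting to reach graphs that exclude a fixed minor. Lemma~\ref{lem:centers} holds in every graph, but we used planarity both to patch along curves and to describe sets of terminals.

\end{document}
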